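# Sharp thresholds for finding rank-one tensors in a subspace, and Fröberg's conjecture for almost all numbers of generators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Johnston–Lovitz–Vijayaraghavan algorithm recovers generic rank-one matrices planted in a subspace of $m\times n$ matrices up to dimension $(1/\sqrt2-o(1))mn$. This is the sharp constant conjectured by Dastidar, Weicht and Wein. We also determine the sharp constant at every higher level of the hierarchy, for tensors of every order. This gives polynomial-time recovery up to dimension $(1-\varepsilon)mn$. The same method proves Fröberg's conjecture for $k$ generic complex forms of fixed degree $d$ in $n$ variables, for all but $o(n^d)$ values of $k$.

## 1. Introduction

### 1.1 Two problems and what was known

**Planted rank-one matrices.** Let $U$ be spanned by $s$ generic rank-one $m\times n$ matrices $v_1,\dots,v_s$ and $R-s$ generic matrices. Given an arbitrary basis of $U$, we want to find the $v_i$.

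The algorithm of Johnston, Lovitz and Vijayaraghavan [JLV] extends those of [DeL, DCC]. At level $D\ge2$ it computes
$$W_D(U)=\operatorname{Sym}^D(U)\cap\operatorname{span}\{v^{\otimes D}:\operatorname{rank}v=1\}.$$
It *succeeds* if $W_D(U)=\operatorname{span}\{v_1^{\otimes D},\dots,v_s^{\otimes D}\}$. The best previous results that I know are as follows.

- Level 2 succeeds for $R\le\frac14(m-1)(n-1)$ [JLV]. That paper also found an error in the earlier genericity proofs of [DeL, DCC].
- Dastidar, Weicht and Wein [DWW] proved that level 2 succeeds for $R\le\frac12(m-1)(n-2)$ and fails for $R>mn/\sqrt2+1$. They conjectured that $1/\sqrt2$ is the true constant.
- For $s=0$, high constant levels reach $R\le(1-\varepsilon)mn$ [DJL]. Extending this to $s>0$ is posed as an open problem in [DWW].

Related conjectures on ideals of general points appear in [TV, GKT].

**Fröberg's conjecture** [Fr] predicts that the quotient of $\mathbb C[x_1,\dots,x_n]$ by $k$ generic forms of degree $d$ has Hilbert series $(1-t^d)^k/(1-t)^n$, truncated at its first nonpositive coefficient.

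It is known for $n\le3$ (Fröberg, Anick), for $k\le n+1$ (Stanley, Watanabe), and in degree $d+1$ [HL]. Aubry, Migliore–Miró-Roig and Nenashev [Ne] obtained further cases; see [BDL] for the history. In 2026, Boij, Dannetun and Lundqvist [BDL] proved it in degree $d+2$ for $d>2$, and through degree $2d-1$ for large $n$. This stops just before the Koszul syzygies appear. For quadrics, it gives the whole series when $k\ge(\frac13+o(1))\binom{n+1}2$.

### 1.2 Results

Let $S$ be a polynomial ring over $\mathbb C$ with $n_a$ variables of *colour* $a$, for $a=1,\dots,c$. It is $\mathbb N^c$-graded. Fix $d\in\mathbb N^c$ with positive entries and $\ell:=|d|\ge2$, and put $N=\dim S_d$.

Asymptotic statements refer to $\min_a n_a\to\infty$, with degrees and $\varepsilon$ fixed. No relation among the $n_a$ is assumed. In multi-index notation, $\dim S_\delta=(1+o(1))n^\delta/\delta!$.

Let $X\subset V:=S_d^*$ be the set of point evaluations. These are the rank-one partially symmetric tensors, together with zero. Matrices correspond to $d=(1,1)$, and symmetric matrices to $d=2$. Define $W_D(U)$ for $U\subset V$ as above, with $v$ ranging over $X$.

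For $\delta\in\mathbb N^c$ put
$$\mu_\delta(p)=\sum_{j\ge0:\ jd\le\delta}\frac{\delta!}{j!\,(d!)^j\,(\delta-jd)!}\,(-p)^j .$$
For $\delta\ge d$, let $p_\delta$ be its least positive zero, which exists by Lemma 6. Put $\rho_D=1-p_{Dd}$.

**Theorem 1.** Fix $D\ge2$ and $\varepsilon>0$, and let all $n_a$ be sufficiently large.

(a) Suppose $0\le s\le R\le(\rho_D-\varepsilon)N$. If $U$ is spanned by generic $v_1,\dots,v_s\in X$ and $R-s$ generic elements of $V$, then $W_D(U)=\operatorname{span}\{v_i^{\otimes D}:i\le s\}$.

(b) Every subspace with $\dim U\ge(\rho_D+\varepsilon)N$ has $\dim W_D(U)=\Omega(N^D)$. In particular, level $D$ fails.

Part (a) is the nonvanishing of a minor with rational coefficients, so it also holds for generic real data.

For matrices, $\mu_{(2,2)}=1-4p+2p^2$. Hence $\rho_2=1/\sqrt2$, as conjectured in [DWW]. More generally $\rho_D=1-1/\lambda_D$, where $\lambda_D$ is the largest zero of the $D$th Laguerre polynomial. Thus $\rho_3\approx0.841$ and $\rho_4\approx0.894$. For symmetric matrices, $\mu_4=1-6p+3p^2$, and the level-2 threshold is $R\sim n^2/\sqrt6$.

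**Theorem 2.** Fix $\delta\ge d$ and $\varepsilon>0$, and let all $n_a$ be sufficiently large. Let $I$ be generated by $k$ generic forms of degree $d$.

(a) If $k\le(p_\delta-\varepsilon)N$, then for all $\gamma\le\delta$,
$$\dim(S/I)_\gamma=\sum_j(-1)^j\binom kj\dim S_{\gamma-jd}.$$

(b) If $k\ge(p_\delta+\varepsilon)N$, then $(S/I)_\delta=0$.

**Corollary 3.** Let $c=1$, and fix $d\ge2$ and $\varepsilon>0$. For large $n$, Fröberg's conjecture holds in all degrees whenever $|k/N-p_j|\ge\varepsilon$ for every $j\ge d$. In particular, it holds for all but $o(N)$ values of $k$.

**Corollary 4.** Fix $\varepsilon>0$. For large $n_a$ and $s\le R\le(1-\varepsilon)N$, the generic planted elements can be recovered, up to scale, in time $N^{O(1/\varepsilon)}$. Consequently, in large dimensions, the following can be decomposed in polynomial time:

- generic $n\times n\times n\times n$ tensors of rank at most $(1-\varepsilon)n^2$;
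- generic $m\times n\times q$ tensors of rank at most $\min\{(1-\varepsilon)mn,\,q\}$;
- generic symmetric tensors of order $2\ell$ and rank at most $(1-\varepsilon)\binom{n+\ell-1}{\ell}$.

The model of computation is that of [JLV]: exact arithmetic and matrix diagonalization. In the first two cases the previous constant was $1/2$ [DWW].

We do not decide what happens within $o(N)$ of a threshold. In particular, we do not determine the exact integer cutoff at level 2. Corollary 3 does not cover $k=o(N)$.

### 1.3 The approach

Nie, Tang and Zhou [NTZ] study rank-one tensor completion by eliminating one factor of $a\otimes b\otimes c$. This leaves bilinear equations in $(a,b)$. They then replace $(aa^T)\otimes(bb^T)$ by a symmetric matrix $G[y]$ with symmetric blocks, where $y$ is a linear functional on biquadratic forms.

We start from this lift, a form of which also underlies [DeL, JLV]. The matrices $G[y]$ annihilated by the bilinear equations $U^\perp$ form exactly $W_2(U)$. Working with $y$, instead of with $2\times2$ minors, turns the problem into one about a Hilbert function.

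In general, multiplication $\operatorname{Sym}^D(S_d)\to S_{Dd}$ is onto, and its kernel consists of the forms vanishing on $X$. Hence $\operatorname{span}\{v^{\otimes D}:v\in X\}=S_{Dd}^*$, and
$$W_D(U)\cong\big(S/(U^\perp)\big)_{Dd}^*.\tag{1}$$
For $L\subset S_d$ we write $h_\delta(L)=\dim(S/(L))_\delta$.

Cutting the variables into blocks turns the equations on $y$ into quantum satisfiability problems (§2). A construction from fast matrix multiplication transfers the resulting estimate to planted subspaces (§3). Sections 4 and 5 make the estimates exact.

We use two standard principles throughout. First, coranks are upper semicontinuous, so one example bounds the generic corank from above. Second, a constructible condition on an irreducible variety either holds generically or fails generically.

## 2. The block model

Let $Y$ be a finite set with a finite family of nonempty subsets $e$, called edges. Repeated edges are allowed. Give each edge a rational weight $p_e>0$. For $T\subset Y$ put
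$$\mu(T)=\sum_\pi\prod_{e\in\pi}(-p_e),$$
where $\pi$ ranges over matchings in $T$, that is, families of disjoint edges contained in $T$. For $v\in T$,
$$\mu(T)=\mu(T\setminus v)-\sum_{v\in e\subset T}p_e\,\mu(T\setminus e).\tag2$$
Put $\mu^+(Y)=\mu(Y)$ if $\mu(T)>0$ for all $T\subset Y$, and $\mu^+(Y)=0$ otherwise.

The next lemma is the tightness of Shearer's bound in the quantum local lemma. It was conjectured in [SMLM] and proved by He, Li, Sun and Zhang [HLSZ]. We include a short proof based on their idea of splitting a vertex space.

**Lemma 5.** Let $b$ be sufficiently divisible. Put $A_v=\mathbb C^b$ and $A_T=\bigotimes_{v\in T}A_v$. If each $L_e\subset A_e$ is spanned by $p_eb^{|e|}$ generic vectors, then
$$\dim\Big(A_Y\Big/\sum_eL_e\otimes A_{Y\setminus e}\Big)\le\mu^+(Y)\,b^{|Y|}.$$

*Proof.* It suffices to find one example using at most the stated numbers of vectors. We induct on $|Y|$; the empty case is trivial. If $\mu(T)\le0$ for a proper subset $T$, then the quotient for $T$ vanishes by induction, and so does the quotient for $Y$.

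Otherwise fix $v\in Y$. For $e\ni v$ put
$$p'_e=\frac{\mu(Y\setminus v)}{\mu(Y\setminus e)},\qquad x_e=\frac{p_e}{p'_e}.$$
If $\sum x_e>1$, scale the $x_e$ down so that their sum is 1. In either case, (2) gives
$$x_0:=1-\sum_e x_e=\frac{\mu^+(Y)}{\mu(Y\setminus v)}.$$

Split $A_v=A_v^0\oplus\bigoplus_{e\ni v}A_v^e$, with dimensions $x_0b$ and $x_eb$. If $e=\{v\}$, take $L_e=A_v^e$. For the other edges through $v$, take $L_e=A_v^e\otimes L'_e$, where $L'_e\subset A_{e\setminus v}$ is spanned by $p'_eb^{|e|-1}$ generic vectors. Choose the remaining $L_e$ generically.

The quotient splits according to the summands of $A_v$. The summand for $e=\{v\}$ is zero. For any other $e\ni v$, the summand is $A_v^e$ tensored with the quotient for $Y\setminus v$ with one extra edge $e\setminus v$ of weight $p'_e$. The value of $\mu$ for that system is
$$\mu(Y\setminus v)-p'_e\,\mu(Y\setminus e)=0,$$
so this summand vanishes by induction. By induction again, the summand for $A_v^0$ has dimension at most $x_0\,\mu(Y\setminus v)\,b^{|Y|}$. ∎

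The *type* of a coloured set is its vector of colour counts. Let $Y$ have type $\gamma$, and take all subsets of type $d$ as edges, each of weight $p$. Counting matchings gives $\mu(Y)=\mu_\gamma(p)$.

**Lemma 6.** Let $\delta\ge d$. Then $p_\delta\in(0,1]$ exists, and $\mu_\gamma(p)>0$ for all $\gamma\le\delta$ and $0\le p<p_\delta$. Moreover $p_{Dd}\le1/D$. When $c=1$, we have $p_j\to0$ as $j\to\infty$.

*Proof.* Let $p^*$ be the least positive zero of any $\mu_\gamma$ with $\gamma\le\delta$. It exists and is at most 1, since $\mu_d=1-p$. For $p<p^*$, (2) shows that $\mu(T)$ is nonincreasing in $T$. Thus $0<\mu_\delta(p)\le\mu_\gamma(p)$. By continuity $\mu_\delta(p^*)=0$, so $p_\delta=p^*$.

Let $Y$ have type $\delta$, and let $v$ lie in $\Delta$ edges. For $p<p_\delta$, monotonicity and (2) give $0<\mu(Y)\le(1-p\Delta)\mu(Y\setminus v)$. Hence $p_\delta\le1/\Delta$. For $\delta=Dd$ we have $\Delta\ge D$. For $c=1$ and $\delta=j$ we have $\Delta=\binom{j-1}{d-1}$. ∎

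**The model.** Fix $\delta\ge d$, a rational $p\in(0,p_\delta)$, and a sufficiently divisible constant $b$. Divide the variables of each colour into consecutively numbered *blocks* of size $b$, leaving fewer than $b$ over.

Let $A_u$ be the span of the variables in block $u$. For a set $G$ of blocks, put $A_G=\prod_{u\in G}A_u\cong\bigotimes_{u\in G}A_u$. For fixed $\gamma$, the spaces $A_G$ with $G$ of type $\gamma$ contain all but a $o(1)$ fraction of the monomials of degree $\gamma$.

From now on, an *edge* is a set $E$ of blocks of type $d$. For each edge choose a generic $L_E\subset A_E$ of dimension $\kappa=pb^\ell$, and put $L=\bigoplus_EL_E$.

For $G$ of type $\gamma\le\delta$, choose a complement $Q_G$ to $\sum_{E\subset G}L_EA_{G\setminus E}$ in $A_G$. Lemmas 5 and 6 give
$$\dim Q_G\le\mu_\gamma(p)\,b^{|G|}.\tag3$$
Therefore
$$(p-o(1))N\le\dim L\le pN,\qquad h_\delta(L)\le(\mu_\delta(p)+o(1))\dim S_\delta.\tag4$$

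## 3. Passing to subspaces spanned by rank-one tensors

For $\ell=2$, the next lemma is a form of the theorem of Brockett and Dobkin [BD] that $t\times h$ by $h\times t$ matrix multiplication takes $t^2+o(t^2)$ multiplications for fixed $h$. We prove it for every order, by aggregating products in the spirit of Pan's method.

**Lemma 7.** For all $h,b\ge1$ and $\eta>0$ there is an integer $t$ with the following property. If $\tau\in(\mathbb C^b)^{\otimes\ell}$ has rank at most $h$, then the subspace
$$\tau\otimes(\mathbb C^t)^{\otimes\ell}\subset(\mathbb C^b\otimes\mathbb C^t)^{\otimes\ell}$$
lies in the span of at most $(1+\eta)t^\ell$ rank-one tensors.

*Proof.* For $h=1$ take $t=1$. We show that if $\tau$ has rank at most $2h$, then for a suitable $t$ independent of $\tau$, the subspace lies in the span of at most $(1+\eta)t^\ell$ tensors of rank at most $h$. Applying the case $h$ to each of these, with $bt$ in place of $b$, proves the case $2h$ with factor $(1+\eta)^2$. This suffices, since $\eta$ is arbitrary.

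Let $M,w$ be large integers. Index a basis of $\mathbb C^t$ by the words in $[w]^{M\ell}$. A *cell* $\omega$ is an $\ell$-tuple of words, and $e_\omega$ is the corresponding basis tensor. Call a cell *special* if two of its words have a letter in common. At most a fraction $\ell^4M^2/w$ of the cells are special. Let $Z$ be the sum of the spaces $(\mathbb C^b)^{\otimes\ell}\otimes e_\omega$ over special cells.

Take a random matrix $\xi$ with rows and columns indexed by $[M]\times[\ell]$. Its entries are uniform in $[w]$ and independent, except that
$$\xi_{(r,i),(r',i')}=\xi_{(r',i'),(r,i)}\qquad\text{when }r\ne r'.$$
Let $\omega_i^r$ be row $(r,i)$, and put $\omega^r=(\omega^r_1,\dots,\omega^r_\ell)$. Then:

- each $\omega^r$ is a uniformly distributed cell;
- $\Pr(\omega^r=\omega^{r'})\le1/w$ for $r\ne r'$;
- the cell $(\omega_1^{r_1},\dots,\omega_\ell^{r_\ell})$ is special whenever the $r_i$ are not all equal.

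The last property gives, for any vectors $y_i^r\in\mathbb C^b$,
$$\bigotimes_{i=1}^\ell\Big(\sum_ry_i^r\otimes e_{\omega_i^r}\Big)\equiv\sum_r\Big(\bigotimes_{i=1}^\ell y_i^r\Big)\otimes e_{\omega^r}\pmod Z.$$
Adding $h$ such identities shows that if every $\tau_r$ has rank at most $h$, then $\sum_r\tau_r\otimes e_{\omega^r}$ is congruent modulo $Z$ to a tensor of rank at most $h$.

Write $\tau=\tau'-\tau''$, with both terms of rank at most $h$. Let $C$ be a set of distinct cells among $\omega^1,\dots,\omega^M$. Consider $\sum_{\omega\in C}\tau''\otimes e_\omega$, together with the $|C|$ tensors obtained from it by changing one $\tau''$ to $\tau'$. Their differences include every $\tau\otimes e_\omega$ with $\omega\in C$. So $|C|+1$ tensors of rank at most $h$ treat all the cells of $C$, modulo $Z$.

Fix $\theta>0$ and proceed greedily. While at least $\theta t^\ell$ cells are untreated, the expected number of distinct untreated cells among the $\omega^r$ is at least $\theta M-M^2/w$. For large $w$ this is at least $\theta M/2$. Treat a set $C$ of at least that size, and repeat. There are at most $2t^\ell/(\theta M)$ rounds.

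Finally, use two tensors for each remaining cell, and add the standard basis of $Z$. The total is at most
$$t^\ell\Big(1+\frac2{\theta M}+2\theta+\frac{b^\ell\ell^4M^2}{w}\Big).$$
Choose $\theta$ small, then $M$ large, then $w$ large. ∎

**Proposition 8.** Fix $\delta\ge d$. If $U$ is spanned by $R\le(1-p_\delta)N$ generic points of $X$, then $h_\delta(U^\perp)=o(\dim S_\delta)$. The same bound holds for the span of $k\ge p_\delta N$ generic forms of degree $d$.

*Proof.* Fix $\eta>0$. Choose a rational $p\in(0,p_\delta)$ with $\mu_\delta(p)<\eta$. Choose $b$ as in §2, and take $t$ from Lemma 7 with $h=b^\ell$, which bounds the rank of every tensor in $(\mathbb C^b)^{\otimes\ell}$.

Use blocks of size $bt$, and replace each $L_E$ of the model by $L_E\otimes(\mathbb C^t)^{\otimes\ell}$. Each quotient of $A_G$ is then tensored with $(\mathbb C^t)^{\otimes|G|}$, so (4) still holds.

Write $V=V_0\oplus\bigoplus_EA_E^*$, where $V_0$ is spanned by the coefficient functionals of the $o(N)$ monomials lying in no $A_E$. Then
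$$L^\perp=V_0\oplus\bigoplus_EU_E,$$
where each $U_E$ has the form $U_E^0\otimes(\mathbb C^t)^{\otimes\ell}$. Apply Lemma 7 to a basis of $U_E^0$. This places $U_E$ in the span of at most $(1+\eta)\dim U_E$ rank-one elements of $A_E^*$.

Each rank-one element of $A_E^*$ is congruent modulo $V_0$ to evaluation at a point supported on the blocks of $E$. By interpolation in at most $\ell$ variables, each coefficient functional is a combination of at most $(\ell+1)^\ell$ evaluations. Hence $L^\perp$ lies in a space $U_1$ spanned by points of $X$, with
$$\dim U_1\le\dim L^\perp+(\eta+o(1))N.$$
It follows that, for large $n$,
$$h_\delta(U_1^\perp)\le h_\delta(L)+(\eta+o(1))N\dim S_{\delta-d}\le C\eta\dim S_\delta,$$
where $C$ depends only on $d$ and $\delta$.

Since $\dim U_1\ge(1-p)N\ge R$, the space $U_1$ contains $R$ independent points of $X$. Their span $U$ satisfies $h_\delta(U^\perp)\le h_\delta(U_1^\perp)$. Semicontinuity gives the first assertion. For the second, we may assume $k\le N$ and use $U^\perp$, with $R=N-k$, as an example. ∎

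## 4. From approximate to exact vanishing

In both proofs below, one surviving squarefree monomial forces a positive proportion of all monomials to survive in a slightly larger problem. This is in the spirit of Green's hyperplane restriction theorem.

### Proof of Theorem 2(b)

Suppose $(S/I)_\delta\ne0$ for generic $I$. Then every fixed nonzero $f\in S_\delta$ lies outside generic $I$. Otherwise each translate of $f$ under $\prod_aGL(n_a)$ would also lie in generic $I$, and finitely many translates span the irreducible representation $S_\delta$.

Form $S^+$ by adding $\lfloor\theta n_a\rfloor$ variables of each colour. Choose the constant $\theta>0$ small enough that $k\ge p_\delta\dim S_d^+$. Let $I^+\subset S^+$ be generated by $k$ generic forms.

Fix a set $T$ of variables of type $n-\delta$. For each set $H$ of variables of type $\delta$ disjoint from $T$, let $x_H$ be their product. Set all variables outside $T\cup H$ to zero. The generators become generic forms in a copy of $S$, so $x_H$ has nonzero image in the quotient. Every other $x_{H'}$ maps to zero.

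Thus the $x_H$ are linearly independent in $S^+/I^+$. Their number is
$$\prod_a\binom{\lfloor\theta n_a\rfloor+\delta_a}{\delta_a}=\Omega(\dim S^+_\delta).$$
This contradicts Proposition 8. ∎

### Proof of Theorem 1(a)

We may assume $\varepsilon\le\rho_D$. Put $R_0=\lfloor(\rho_D-\varepsilon/2)N\rfloor$. Let $v_1,\dots,v_{R_0}$ be the evaluations at generic points $x_1,\dots,x_{R_0}$. They are independent, because $X$ spans $V$. Let $U_0$ be their span.

Put $B_j=(S/(U_0^\perp))_{jd}$. Let $z_1,\dots,z_{R_0}\in B_1=U_0^*$ be the dual basis, so that the class of $f\in S_d$ is $\sum_if(x_i)z_i$. The degree-$D$ monomials in the $z_i$ span $B_D$.

**Step 1: $B_D$ is spanned by the powers $z_i^D$ and the squarefree monomials.**

Take any other monomial, and let $F$ be its set of indices. It is divisible by $z_i^2z_j$ for some $i\ne j$.

Write $d=d'+d''$ with both parts nonzero. Since $|F|\le D$, there are products of linear forms $\alpha\in S_{d'}$ and $\beta\in S_{d''}$ that equal 1 at $x_i$ and vanish at $x_k$ for all $k\in F\setminus i$.

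Let $S'$ be the subring generated by the single-colour linear forms vanishing at $x_i$. It has $n_a-1$ variables of each colour, so $\dim S'_d=(1-o(1))N\ge R_0$. The other points are generic, and therefore impose independent conditions on $S'_d$. Hence some $\varphi\in S'_d$ has class $z_j$.

Write $\varphi=\sum_r\alpha_r\beta_r$ with $\alpha_r\in S'_{d'}$ and $\beta_r\in S'_{d''}$. Then
$$(\alpha\beta)\,\varphi=\sum_r(\alpha\beta_r)(\alpha_r\beta).$$
The class of $\alpha\beta$ has the form $z_i+\sum_{k\notin F}c_kz_k$. Each $\alpha\beta_r$ and each $\alpha_r\beta$ vanishes at all $x_k$ with $k\in F$. So in $B_2$,
$$z_iz_j=-\sum_{k\notin F}c_kz_jz_k+q,$$
where $q$ is a quadratic form in the $z_k$ with $k\notin F$. Evaluating at those $x_k$ shows that $q$ has no square terms.

Substitute this relation into our monomial. A factor $z_i$ remains, so every resulting monomial has more than $|F|$ distinct indices. Repeating the substitution proves Step 1.

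**Step 2: the squarefree monomials vanish in $B_D$.**

Suppose not. By symmetry, each of them is nonzero for generic points.

Take $R_1=\lfloor\rho_DN\rfloor$ generic points, and fix a set $T$ of $R_0-D$ indices. For each $D$-set $H$ disjoint from $T$, consider $z_H=\prod_{i\in H}z_i$ in the quotient belonging to these $R_1$ points. Map this quotient onto the one belonging to the $R_0$ points indexed by $T\cup H$. Then $z_H$ has nonzero image, and every other $z_{H'}$ maps to zero.

So the $z_H$ are independent. There are $\binom{R_1-R_0+D}{D}=\Omega(N^D)$ of them, contradicting Proposition 8 with $\delta=Dd$.

Steps 1 and 2 give $\dim B_D\le R_0$. By (1),
$$W_D(U_0)=\operatorname{span}\{v_i^{\otimes D}:i\le R_0\}.$$

**Step 3: arbitrary $s$ and $R$.**

For large $n$ we have $R<R_0$. Consider
$$U=\operatorname{span}\{v_1,\dots,v_s,\ v_{s+1}+v_{R_0},\dots,v_R+v_{R_0}\}\subset U_0.$$
Every element of $W_D(U)$ has the form $\sum c_iv_i^{\otimes D}$. Contracting with $z_i^{\otimes(D-1)}$ gives $c_iv_i\in U$. But $v_i\in U$ only for $i\le s$, so $\dim W_D(U)=s$.

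By semicontinuity, a generic planted subspace with these parameters has $\dim W_D\le s$. The $D$th powers of its planted elements are independent and lie in $W_D$, so they span it. ∎

## 5. No unexpected syzygies below the threshold

The block model controls monomials whose variables lie in distinct blocks. Repeated blocks can create extra syzygies. We show that all of these disappear on passing to a subspace of $L$ of small relative codimension.

### 5.1 Regularity in bounded degree

Let $\mathcal M$ be an $\mathbb N^r$-graded module over a polynomial ring, with finite-dimensional components. Let $\Lambda$ be a finite-dimensional graded space of ring elements of nonzero degrees. Call $\Lambda$ *$\delta$-regular on $\mathcal M$* if the Koszul homology $H_1(\Lambda;\mathcal M)$ vanishes in all degrees $\le\delta$. This is an open condition on a homogeneous basis of $\Lambda$.

For $\Lambda=\Lambda_0\oplus\mathbb Cg$ there is the standard exact sequence
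$$0\to \frac{H_1(\Lambda_0;\mathcal M)}{gH_1(\Lambda_0;\mathcal M)}\to H_1(\Lambda;\mathcal M)\to\ker\big(g\mid\mathcal M/\Lambda_0\mathcal M\big)(-\deg g)\to0.\tag5$$
We use three facts.

**(R1)** Graded subspaces inherit $\delta$-regularity. This follows from (5) by considering a minimal degree in which $H_1(\Lambda_0;\mathcal M)$ is nonzero.

**(R2)** Suppose $\mathcal M$ has a filtration by graded submodules that is finite in each degree. Then $\delta$-regularity on $\operatorname{gr}\mathcal M$ implies $\delta$-regularity on $\mathcal M$. This follows from the long exact sequence of Koszul homology.

**(R3)** Let $g_1,\dots,g_k\in S_d$ be a basis of $\Lambda$, and let $K_i$ be the kernel of $g_i$ on $S/(g_1,\dots,g_{i-1})$. Adding one generator at a time gives the identity of Hilbert series
$$\operatorname{HS}_{S/(\Lambda)}=(1-t^d)^k\operatorname{HS}_S+\sum_i(1-t^d)^{k-i}\,t^d\operatorname{HS}_{K_i}.\tag6$$
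If $\Lambda$ is $\delta$-regular on $S$, then (R1) and (5) show that no $t^d\operatorname{HS}_{K_i}$ has a term of degree $\le\delta$.

### 5.2 Reduction to monomial ideals

Return to the model of §2, with blocks of size $b$. We discard the leftover variables, since adjoining variables preserves $\delta$-regularity.

Choose a basis of each $L_E$, and regard these vectors as the variables of $P=\operatorname{Sym}(L)$. Write $E(f)$ for the edge of a variable $f$. Then $S$ is a $P$-module. For a set $F$ of blocks, let $J_F\subset P$ be generated by

- the variables $f$ with $E(f)\cap F\ne\varnothing$;
- the products $ff'$ with $E(f)\cap E(f')\ne\varnothing$, including squares.

**Lemma 9.** Put $D=|\delta|$. Suppose $L'\subset L$ is $D$-regular on $P/J_F$, in the standard grading, for every $F$ with $|F|\le D$. Then $L'$ is $\delta$-regular on $S$.

*Proof.* Let $G$ have type at most $\delta$. Consider the multiplication map
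$$\bigoplus_{\pi\text{ matching in }G}\Big(\bigotimes_{E\in\pi}L_E\Big)\otimes Q_{G\setminus\bigcup\pi}\longrightarrow A_G.\tag7$$
It is onto, by the definition of $Q_G$ and induction on $|G|$. By (3), its source has dimension at most
$$b^{|G|}\sum_\pi p^{|\pi|}\,\mu\big(G\setminus{\textstyle\bigcup}\pi\big)=b^{|G|}\sum_{\pi'}\ \sum_{\pi\subset\pi'}p^{|\pi|}(-p)^{|\pi'|-|\pi|}=b^{|G|}.$$
Here $\pi'$ ranges over matchings in $G$, and only the empty one contributes. So (7) is an isomorphism.

Give each monomial of $S$ its *block degree* $\nu=(\nu_u)$, and let $S_{[\nu]}$ be the corresponding component. Define its *weight* to be $\sum_{u:\nu_u\ge2}\nu_u$. Multiplication by $f\in L_E$ preserves the weight if $E\cap\operatorname{supp}\nu=\varnothing$, and increases it otherwise.

Filter $S$ by the $P$-submodules spanned by monomials of weight at least $i$, for $i\ge0$. On $\operatorname{gr}S$, the element $f$ acts by ordinary multiplication in the first case and by zero in the second.

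As a vector space, $S=\bigoplus_{\nu,G}S_{[\nu]}A_G$, where $\nu$ has no entry equal to 1 and $G$ is disjoint from $\operatorname{supp}\nu$. Restricting to pairs $(\nu,G)$ of degree at most $\delta$, we obtain a $P$-linear map
$$\bigoplus_{\nu,G}\big(S_{[\nu]}Q_G\big)\otimes_{\mathbb C}P/J_{G\cup\operatorname{supp}\nu}\longrightarrow\operatorname{gr}S.$$
The ring $P/J_F$ is the direct sum of the spaces $\bigotimes_{E\in\pi}L_E$ over matchings $\pi$ avoiding $F$. Hence (7) shows that this map is bijective in all degrees $\le\delta$.

Each set $G\cup\operatorname{supp}\nu$ has at most $D$ blocks, and only $P$-degrees at most $D$ contribute in these degrees. So $L'$ is $\delta$-regular on $\operatorname{gr}S$. Apply (R2). ∎

### 5.3 A large regular subspace

**Lemma 10.** Fix $D$ and $\eta>0$. For large $n$, there is $L'\subset L$ with $\dim L'\ge(1-\eta)\dim L$ that is $D$-regular on $P/J_F$ for every $F$ with $|F|\le D$.

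*Proof.* Put $K=2D\ell^3$, and fix an integer $M>K$ with $DK/M<\eta/2$.

**Partitions of the edges.** For $r\in[D]$, let $\sigma_r$ add $M^{r-1}$ to the number of every block of an edge, whenever this stays in range. Cut each maximal progression $E,\sigma_rE,\sigma_r^2E,\dots$ into consecutive runs of $M$ edges. Call these runs *full $r$-classes*. Each of the fewer than $M$ edges left at the end becomes a singleton $r$-class.

A leftover edge contains a block within $M^D$ of the end of its range. So the singletons make up a $o(1)$ fraction of all edges.

The classes have two properties.

1. A block lies in at most $\ell$ edges of any one class.
2. If $r\ne r'$, at most $\ell^2$ blocks are used by both a given $r$-class and a given $r'$-class.

The first is immediate. For the second, the blocks used by an $r$-class lie in $\ell$ translates of $M^{r-1}\{0,\dots,M-1\}$. Translates belonging to different $r$ share at most one point, because $iM^{r-1}=i'M^{r'-1}$ has no solution with $0<i,i'<M$.

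**The subspace.** For a class $C$ put $L_C=\bigoplus_{E\in C}L_E$. If $C$ is full, choose a generic $\Lambda_C\subset L_C$ of codimension $K\kappa$. It meets every sum of at most $K$ of the spaces $L_E$ only in zero. If $C$ is a singleton, put $\Lambda_C=0$. Define
$$\Lambda_r=\bigoplus_{r\text{-classes }C}\Lambda_C,\qquad L'=\bigcap_{r=1}^D\Lambda_r.$$
The codimension of $L'$ in $L$ is at most $(DK/M+o(1))\dim L\le\eta\dim L$.

**Polarization.** Fix $F$ and $1\le j\le D$. We must show that $H_1(L';P/J_F)_j=0$.

Take $j$ copies $f^{(1)},\dots,f^{(j)}$ of each variable, with the natural $\mathbb N^j$-grading. Let $\widetilde P$ be the polynomial ring in these variables modulo the following monomials:

- $f^{(r)}$, when $E(f)$ meets $F$;
- $f^{(r)}g^{(r')}$, when $r\ne r'$ and $E(f)$ meets $E(g)$.

Put $\widetilde L=\bigoplus_{r\le j}(L')^{(r)}$ and $\mathbf 1=(1,\dots,1)$. The symmetric group $\mathfrak S_j$ permutes the copies, and so acts on the degree-$\mathbf1$ part of the Koszul complex of $\widetilde L$ on $\widetilde P$.

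Forgetting superscripts identifies the coinvariants in homological degree $i$ with $\bigwedge^iL'\otimes(P/J_F)_{j-i}$, compatibly with the differentials. Taking coinvariants is exact in characteristic zero. It therefore suffices to show that $\widetilde L$ is $\mathbf1$-regular on $\widetilde P$.

By (R1), it suffices to show this for the larger space
$$\widetilde\Lambda=\bigoplus_{r\le j}\Lambda_r^{(r)},$$
in which each copy uses a different partition.

**Splitting the complex.** Refine the grading by recording, for each $f^{(r)}$, both $r$ and the $r$-class of $E(f)$. Both $\widetilde P$ and $\widetilde\Lambda$ are graded in this finer sense.

In degrees $\le\mathbf1$, a component of the Koszul complex is specified by a set $T\subset[j]$ and one $r$-class $C_r$ for each $r\in T$. It is also a component of the Koszul complex of $\bigoplus_{r\in T}\Lambda_{C_r}^{(r)}$ on the ring
$$\operatorname{Sym}\Big(\bigoplus_{r\in T}L_{C_r}^{(r)}\Big)\Big/J,\tag8$$
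where $J$ is generated by those defining monomials of $\widetilde P$ that involve only these variables.

Call $E\in C_r$ *bad* if it meets $F$, or meets an edge of $C_{r'}$ for some $r'\in T\setminus r$. Call the corresponding variables in copy $r$ bad as well. By properties 1 and 2, each $C_r$ has at most $\ell(D+D\ell^2)\le K$ bad edges.

Hence $\bigoplus_r\Lambda_{C_r}^{(r)}$ meets the span of the bad variables only in zero. Extend it to a complement $\Gamma$ of that span. The generators of $J$ involve only bad variables, so (8) is isomorphic to
$$\big(\mathbb C[\text{bad variables}]/J\big)\otimes\operatorname{Sym}(\Gamma).$$
A basis of $\bigoplus_r\Lambda_{C_r}^{(r)}$ is part of a set of polynomial variables for the second factor. It is therefore a regular sequence, and $H_1$ vanishes on this component. ∎

### 5.4 Proofs of Theorems 2(a) and 1(b)

For Theorem 2(a), choose $p$ close to $p_\delta$ and $\eta$ small. Lemmas 9 and 10 give a $\delta$-regular subspace of $S_d$ of dimension at least $(p_\delta-\varepsilon)N$. By (R1) and openness, the span of $k$ generic forms is $\delta$-regular for every $k\le(p_\delta-\varepsilon)N$. The formula follows from (R3). ∎

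For Theorem 1(b), put $\delta=Dd$ and $k=\lfloor(p_\delta-\varepsilon)N\rfloor$. The space $U^\perp$ can be spanned by $k$ forms. By (1), semicontinuity and Theorem 2(a),
$$\dim W_D(U)\ge\sum_j(-1)^j\binom kj\dim S_{\delta-jd}=\big(\mu_\delta(p_\delta-\varepsilon)+o(1)\big)\dim S_\delta.$$
The constant is positive by Lemma 6, and $\dim S_{Dd}=\Theta(N^D)$. ∎

## 6. Proofs of the corollaries

*Proof of Corollary 3.* The case $k\ge N$ is trivial, so assume $k/N<1=p_d$. Since $p_j\to0$, the hypothesis forces $k/N\ge\varepsilon$.

Let $j$ be the largest index with $p_j>k/N$. It is bounded in terms of $d$ and $\varepsilon$, and
$$p_{j+1}+\varepsilon\le k/N\le p_j-\varepsilon.$$
By Theorem 2, the Hilbert series agrees with $(1-t^d)^k/(1-t)^n$ through degree $j$, and vanishes from degree $j+1$ on.

The generators span a $j$-regular space by §5.4. So the last sum in (6) has a nonnegative coefficient in degree $j+1$. Hence the coefficient of $t^{j+1}$ in $(1-t^d)^k/(1-t)^n$ is nonpositive, and the Hilbert series is the predicted truncation.

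Finally, the $\varepsilon$-neighbourhood of $\{p_j\}$ is a finite union of intervals whose total length tends to zero with $\varepsilon$. This gives the last assertion. ∎

*Proof of Corollary 4.* Take $D=\max\{2,\lceil2/\varepsilon\rceil\}$. Lemma 6 gives $\rho_D\ge1-\varepsilon/2$, so Theorem 1(a) applies.

Compute $W_D(U)$ by linear algebra in time $N^{O(D)}$. Its contractions with all $(D-2)$-tuples of coordinate covectors span $\operatorname{span}\{v_i^{\otimes2}\}$. Given this space, with the $v_i$ linearly independent, simultaneous diagonalization recovers the $v_i$ up to order and scale in polynomial time [JLV; see also DWW, §2].

Each tensor in the corollary has the form $\sum_{i\le R}v_i\otimes w_i$, with generic $v_i\in X$ and linearly independent $w_i$. Here $d=(1,1)$ in the first two cases and $d=\ell$ in the third. The image of the corresponding flattening is $\operatorname{span}\{v_i\}$. Recover the $v_i$, and then solve a linear system for the $w_i$. ∎
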